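# Optimal eigenvalue bounds for graphs with an excluded minor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $k$-th Laplacian eigenvalue of an $n$-vertex $K_h$-minor-free graph of maximum degree $\Delta$ is $O(\Delta h^2k/n)$. This is optimal. It gives the sharp form of a conjecture of Spielman and Teng and answers a question left open by Kolbe and Spalding-Jamieson. The bound extends to weighted graphs and to Kirchhoff Laplacians on metric graphs. It follows from a sharp estimate for vertex extremal length, which also implies the recently proved Alon–Seymour–Thomas separator conjecture.

## 1. Introduction

We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$. Graphs are finite, and simple unless stated otherwise. Throughout, $h\ge3$.

### Previous results

Spielman and Teng [ST] proved that an $n$-vertex planar graph of maximum degree $\Delta$ has $\lambda_2\le 8\Delta/n$. Amini and Cohen-Steiner [ACS] bounded all eigenvalues of graphs of genus $g$. Plümer [Pl] extended these results to weighted graphs and metric graphs. Kolbe and Spalding-Jamieson [KS] then obtained the optimal genus bound $\lambda_k\lesssim\Delta(g+k)/n$.

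For $K_h$-minor-free graphs, Spielman and Teng conjectured that $\lambda_2\lesssim\Delta h^c/n$ for some constant $c$. The main known bounds are as follows.

| Source | Bound |
|---|---|
| Biswal, Lee, Rao [BLR] | $\lambda_2\lesssim\Delta h^6\log h/n$ |
| Kelner, Lee, Price, Teng [KLPT] | $\lambda_k\lesssim\Delta k\,h^6\log h/n$ |
| Spalding-Jamieson [SJ] | $\lambda_2\lesssim\Delta(h\log h\log\log h)^2/n$ |
| Kolbe, Spalding-Jamieson [KS] | $\lambda_k\lesssim\Delta k\,h^2\log^2h/n$ |

The introduction of [KS] asks whether the best possible exponent $c=2$ can be attained, and leaves this open. The remaining factor $\log^2h$ is the square of the padding parameter of $K_h$-minor-free metrics. That parameter has order $\log h$ [CF], so better padded decompositions cannot remove the factor.

The corresponding problem for separators was settled very recently. Lin [Li] and Conroy, Le and Spalding-Jamieson [CLS] proved the conjecture of Alon, Seymour and Thomas [AST] that $K_h$-minor-free graphs have balanced separators of size $O(h\sqrt n)$. Using such a separator as a test cut gives only $\lambda_2\lesssim\Delta h/\sqrt n$.

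### New results

Give $G=(V,E)$ conductances $c:E\to[0,\infty)$ and masses $m:V\to[0,\infty)$. Put
$$\mathcal E(f)=\sum_{uv\in E}c(uv)(f(u)-f(v))^2,\qquad \Delta_c=\max_v\sum_{e\ni v}c(e),$$
$$\lambda_k=\inf_{\mathcal F}\ \max_{0\ne f\in \mathcal F}\frac{\mathcal E(f)}{\sum_v m(v)f(v)^2}.$$
Here $\mathcal F$ ranges over the $k$-dimensional spaces of functions on which the denominator is positive definite. Let $m^{(k)}$ be the total mass that remains after the $k-1$ heaviest vertices are removed.

**Theorem 1.** *If $G$ has no $K_h$ minor and $m^{(k)}>0$, then*
$$\lambda_k\lesssim\frac{h^2k\,\Delta_c}{m^{(k)}}.$$

Here are three special cases. In each, the values of $k$ with $m^{(k)}<m(V)/2$ are covered by the trivial bound $\lambda_k\le2\Delta$ or $\lambda_k\le2$.

* The ordinary Laplacian satisfies $\lambda_k\lesssim\Delta h^2k/n$ for $1\le k\le n$.
* The Steklov eigenvalues with boundary $B$ (take $m=\mathbf 1_B$) satisfy $\sigma_k\lesssim\Delta h^2k/|B|$.
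* Every reversible Markov chain $P$ on $G$ with stationary law $\pi$ satisfies $\lambda_k(I-P)\lesssim h^2k\|\pi\|_\infty$.

Each improves the corresponding bound in [KS] by a factor $\log^2h$. Section 6 shows that the dependence on $h$, $k$ and $\Delta$ is simultaneously optimal.

The heart of the paper is a statement about vertex extremal length. A *weight* is a function $\omega:V\to[0,\infty)$, and $\|\omega\|^2=\sum_v\omega(v)^2$. The *length* of a path is the sum of $\omega$ over all its vertices, including both ends. Let $d_\omega(A,B)$ be the least length of a path from $A$ to $B$, or $\infty$ if there is none. Fix
$$\delta=1/100.$$

**Theorem 2.** *Let $G$ have no $K_h$ minor, and let $\mu$ be a probability measure on $V$. There are sets $A,B\subseteq V$, not necessarily disjoint, and a weight $\omega$ such that*
$$\mu(A),\mu(B)\ge\delta,\qquad d_\omega(A,B)\ge1,\qquad\|\omega\|^2\lesssim h^2 .$$

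There is no assumption on degrees. Up to the value of the constant, Theorem 2 strengthens the separator theorem of [Li, CLS], which is the case of unit costs and uniform $\mu$ in the next statement.

**Corollary 3.** *Let $G,\mu$ be as in Theorem 2 and let $\kappa:V\to[0,\infty)$. There is $S\subseteq V$ with $\sum_{v\in S}\kappa(v)\lesssim h\|\kappa\|$ such that every component of $G-S$ has measure at most $1/2$.*

Finally, let $\mathcal G$ be a compact connected metric graph with edge lengths $l_e$ and total length $L$. Loops and parallel edges are allowed. Put $d_*=\max_v\sum_{e\ni v}1/l_e$, counting loops twice. For planar $\mathcal G$, Plümer [Pl] proved that the Kirchhoff Laplacian satisfies $\lambda_2(\mathcal G)\le16\pi^2d_*/L$. We extend this to all eigenvalues and all excluded minors.

**Theorem 4.** *If $h\ge4$ and the graph underlying $\mathcal G$ has no $K_h$ minor, then for every $k\ge1$,*
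$$\lambda_k(\mathcal G)\lesssim\frac{h^2k\,d_*}{L}+\frac{k^2}{L^2}.$$

### Method and credit

Suppose that the conclusion of Theorem 2 fails. Section 3 finds a minor containing a path whose vertices can be joined to one another by random walks of low congestion. Section 4 assembles these walks into random trees. The low edges of a tree are short and numerous, and the high edges are longer and rare. When two edges cross, the higher one has priority. The resulting losses are summable over the levels, so no logarithm appears.

A dense minor would not be enough, since a dense graph on $q$ vertices may have no complete minor larger than $O(q/\sqrt{\log q})$. We therefore use longer and longer intervals of the path as switches that supply the missing adjacencies.

Several ingredients come from earlier work. The duality between weights and $\ell_2$-congestion is used as in [BLR]. Building minors from randomly sampled flow paths follows Korhonen and Lokshtanov [KL] and [KS]. Optimal transport is also central in [Li, CLS], where it produces a short walk meeting given sets. We use the path argument of Gyárfás [Gy] and a version of the standard pruning argument for expanders. Higher eigenvalues are bounded through disjointly supported test functions, as in [Ko, KLPT].

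The proofs of Theorems 1 and 2 use no external result beyond elementary probability and finite Kantorovich duality. The constants are large and we do not optimize them.

## 2. Preliminaries and plan

The function $d_\omega$ satisfies the triangle inequality, and $d_\omega(x,x)=\omega(x)$. Setting the diagonal to zero gives a pseudometric $d^\circ_\omega$. A function $f$ is *$\omega$-Lipschitz* if $|f(x)-f(y)|\le d_\omega(x,y)$ for all $x,y$.

We write $\nu(f)=\int f\,d\nu$. *Kantorovich duality* says that, for probability measures $\sigma,\sigma'$ on a connected graph, the minimum of $\mathbb E\,d_\omega^\circ(x,y)$ over all couplings of $\sigma$ and $\sigma'$ equals the maximum of $\sigma'(f)-\sigma(f)$ over $\omega$-Lipschitz $f$.

Let $\gamma$ be a random variable whose values are walks. Its *load* is the vector $\ell_\gamma(v)=\mathbb P(v\in\gamma)$. If $\gamma,\gamma'$ are independent, then
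$$\mathbb P(\gamma\text{ and }\gamma'\text{ share a vertex})\le\langle\ell_\gamma,\ell_{\gamma'}\rangle\le\|\ell_\gamma\|\,\|\ell_{\gamma'}\|.\tag{1}$$

**Lemma 5.** *Let $\mathcal L\subseteq[0,\infty)^V$ be nonempty, compact and convex, and let $r\ge0$. Suppose that for every weight $\omega$ some $\ell\in\mathcal L$ satisfies $\langle\ell,\omega\rangle\le r\|\omega\|$. Then some $\ell\in\mathcal L$ has $\|\ell\|\le r$.*

*Proof.* The point $\ell_0\in\mathcal L$ of least norm satisfies $\langle\ell,\ell_0\rangle\ge\|\ell_0\|^2$ for all $\ell\in\mathcal L$. Take $\omega=\ell_0$. ∎

Call $(G,\mu)$ *$M$-concentrated* if $G$ is connected and, for every weight $\omega$,
$$d_\omega(A,B)\le\|\omega\|/\sqrt M\qquad\text{whenever }\mu(A),\mu(B)\ge\delta.\tag{2}$$

Let $P$ be a path with $N$ vertices in some graph. An *excursion* is a walk whose two ends lie on $P$ and whose other vertices, of which there is at least one, do not.

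We call $P$ *linked* if the following holds for all $K\ge1$ and all integers $D\ge1$. Suppose $p,p_1,\dots,p_D$ are probability measures on $V(P)$ with
$$p\le K/N\qquad\text{and}\qquad\frac1D\sum_kp_k\le K/N$$
pointwise. Then there are random excursions $\gamma_1,\dots,\gamma_D$ such that the first vertex of $\gamma_k$ has law $p$, its last vertex has law $p_k$, and
$$\Big\|\frac1D\sum_k\ell_{\gamma_k}\Big\|\le\frac{200\,K\log_2(2D)}{\sqrt N}.\tag{3}$$

**Proposition 6.** *If $(G,\mu)$ is $256N$-concentrated for a positive integer $N$, then some minor of $G$ contains a linked path with $N$ vertices.*

**Proposition 7.** *There are absolute constants $\varepsilon$, a negative power of two, and $q_0$ with the following property. If $q\ge q_0$ is a power of two, then every graph containing a linked path with $q^2/\varepsilon^3$ vertices has a complete minor of order at least $q/100$.*

*Proof of Theorem 2 from these propositions.* We may assume that $G$ is connected, since joining its components by bridges creates no $K_h$ minor and increases no distance.

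Let $q$ be the least power of two with $q\ge\max(q_0,100h)$, and put $M=256q^2/\varepsilon^3\lesssim h^2$. By the propositions, $(G,\mu)$ is not $M$-concentrated. Take $A,B,\omega$ violating (2), and scale $\omega$ so that $d_\omega(A,B)=1$. Then $\|\omega\|^2<M$. ∎

## 3. Proof of Proposition 6

Put $M=256N$.

### Step 1. A path whose deletion preserves concentration

Call $X\subseteq V$ *thin* if some weight $\rho$ satisfies
$$\|\rho\|^2\le M/5\qquad\text{and}\qquad\mu\{x:d_\rho(x,X)\ge1\}>3/4.$$
The empty set is thin. For any $X$ and any $\rho$ with $\|\rho\|^2<M$, the set $F=\{x:d_\rho(x,X)\ge1\}$ satisfies
$$\mu(F\cap X)<\delta,\tag{4}$$
by (2) with $A=B=F\cap X$.

There is a path $X^*$ such that every component of $G-X^*$ has measure at most $1/2$. To find it, start at any vertex $v_1$. As long as $G-\{v_1,\dots,v_i\}$ has a component $C_i$ of measure greater than $1/2$, choose a neighbour $v_{i+1}\in C_i$ of $v_i$. Such a neighbour exists because $C_i$ is a component of $C_{i-1}-v_i$, where $C_0=G$.

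The path $X^*$ is not thin. Otherwise, take a witnessing weight $\rho$ and the corresponding set $F$. By (4), $\mu(F\setminus X^*)>3/4-\delta$. The components of $G-X^*$ cut $F\setminus X^*$ into parts of measure at most $1/2$. These parts can be grouped into two sets of measure at least $\delta$. Every path between the two sets meets $X^*$, so it has $\rho$-length at least $1$. This contradicts (2).

Let $X$ be the shortest initial segment of $X^*$ that is not thin, and let $z$ be its last vertex. Take a witness for $X-z$, and raise its value at $z$ to $1$ if it is smaller. The resulting weight $\rho$ satisfies
$$\|\rho\|^2\le M/5+1<M/4,$$
and the set $F=\{x:d_\rho(x,X)\ge1\}$ has measure greater than $3/4$.

Let $A,B\subseteq F\setminus X$ have measure at least $\delta$, and let $\|\omega\|=\sqrt M/2$. Since $\|\omega+\rho\|<\sqrt M$, some $A$–$B$ path has $(\omega+\rho)$-length less than $1$. This path starts in $F$, so it avoids $X$.

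In particular, any two such sets are joined by a path in $G-X$. Grouping components as above, we see that one component $H$ of $G-X$ contains all of $F\setminus X$ except a set of measure less than $\delta$. Put $R_0=F\cap V(H)$. By (4), $\mu(R_0)>3/4-2\delta$. By scaling, every weight $\omega$ on $H$ satisfies
$$d^H_\omega(A,B)\le2\|\omega\|/\sqrt M\qquad\text{for }A,B\subseteq R_0\text{ with }\mu(A),\mu(B)\ge\delta,\tag{5}$$
where $d^H$ denotes distance within $H$.

### Step 2. A Poincaré inequality

Consider triples $(U,W,\zeta)$, where $U\subseteq W\subseteq R_0$ and $\zeta$ is a weight on $H$, such that
$$d^H_\zeta(U,R_0\setminus W)\ge1,\qquad\mu(W)\le4\mu(U),\qquad\|\zeta\|^2\le M\mu(U),\qquad\mu(U)<\delta.\tag{6}$$
One example is $(\emptyset,\emptyset,0)$. Choose a triple with $|W|$ maximal, and put $R=R_0\setminus W$. Then $\mu(R)>3/4-6\delta>1/2$. Let $\nu$ be $\mu$ conditioned on $R$.

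We claim that every $\omega$-Lipschitz function $f$ on $H$ satisfies
$$\nu\big(|f-\nu(f)|\big)\le3\|\omega\|/\sqrt N.\tag{7}$$
If $\omega=0$, then $f$ is constant. So we may assume that $\|\omega\|^2=M$ and that $0$ is a $\nu$-median of $f$. Put $t(s)=\mu\{x\in R:f(x)>s\}$. The set $R\cap\{f\le0\}$ has measure at least $1/4$, so (5) gives $t(2)<\delta$.

Choose $s\in\{2,4,8,\dots\}$ maximizing $s^2t(s)$, and suppose that $s^2t(s)>4$. Then $s\ge4$, and maximality gives $t(s/2)\le4t(s)$. Put
$$U'=R\cap\{f>s\},\qquad W'=R\cap\{f>s/2\},\qquad\zeta'=2\omega/s.$$
Then $d^H_{\zeta'}(U',R\setminus W')\ge1$ and $\|\zeta'\|^2=4M/s^2<M\mu(U')$. Hence the triple
$$(U\cup U',\ W\cup W',\ \max(\zeta,\zeta'))$$
satisfies the first three conditions in (6).

Moreover $\mu(U\cup U')<2\delta$ and $\mu(R\setminus W')\ge1/4$. If $\mu(U\cup U')\ge\delta$, then (5) would give $1\le2\sqrt{2\delta}$, which is false. So the fourth condition holds too. Since $W'\ne\emptyset$, this contradicts the maximality of $|W|$.

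Thus $t(2^j)\le4\cdot4^{-j}$ for all $j\ge1$, and
$$\int_Rf^+\,d\mu\le2+\sum_{j\ge1}2^jt(2^j)\le6.$$
The same holds for $-f$. Therefore $\nu(|f|)\le24$ and $\nu(|f-\nu(f)|)\le48$, which is (7).

If $f$ and $g$ are $\omega$-Lipschitz, so are $\max(f,g)$ and $(f-g)/2$. Since $\max(f,g)=(f+g)/2+|f-g|/2$, inequality (7) gives
$$\nu(\max(f,g))\le\max(\nu(f),\nu(g))+3\|\omega\|/\sqrt N.$$
Now let $f_1,\dots,f_D$ be $\omega$-Lipschitz with $\nu(f_k)=0$. Combining the $2D$ functions $\pm f_k$ in pairs, for $\lceil\log_2(2D)\rceil$ rounds, gives
$$\nu\big(\max_k|f_k|\big)\le6\log_2(2D)\,\|\omega\|/\sqrt N.\tag{8}$$

### Step 3. Paths from $\nu$ to $X$

Let $\omega$ be a weight on $G$ with $\|\omega\|^2=M/5$. Since $X$ is not thin, the set $\{d_\omega(\cdot,X)<1\}$ has $\mu$-measure at least $1/4$. The set $\{d_\omega(\cdot,X)>3/2\}$ is at distance more than $1/2>1/\sqrt5$ from it. By (2), the latter set has $\mu$-measure less than $\delta$. After scaling, every weight $\omega$ therefore satisfies
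$$\nu\{x:d_\omega(x,X)\le4\|\omega\|/\sqrt M\}\ge1/2 .$$

Consider the random paths that meet $X$ exactly in their last vertex and whose first vertex has law at most $2\nu$. Their loads form a compact convex set. Given $\omega$, sample $x$ from $\nu$ conditioned on the set just displayed, and follow a shortest path until it first reaches $X$. This random path has expected length at most $4\|\omega\|/\sqrt M$. By Lemma 5, some random path $\eta$ in the class satisfies
$$\|\ell_\eta\|^2\le16/M=1/(16N).$$
All vertices of $\eta$ except the last lie in $H$.

On $X$, the load $\ell_\eta$ is the law of the last vertex. Call $v\in X$ *light* if $\ell_\eta(v)\le1/(8N)$. The other vertices of $X$ carry probability at most $8N\|\ell_\eta\|^2\le1/2$.

Move along $X$, and close an interval whenever its light vertices have accumulated probability at least $1/(8N)$. Each interval uses light probability at most $1/(4N)$, so we obtain at least $N$ consecutive intervals. Contract each of the first $N$ to a vertex, and delete the rest of $X$. This produces a path $P$ with $N$ vertices in a minor of $G$.

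For a probability measure $p$ on $V(P)$, define $\eta_p$ by sampling an interval from $p$ and conditioning $\eta$ to end in it. If $p\le K/N$, the law of $\eta_p$ is at most $8K$ times the law of $\eta$. Viewed in the minor, $\eta_p$ then has three properties:

* its first vertex has law at most $16K\nu$;
* its load off $P$ has norm at most $2K/\sqrt N$;
* its load on $P$ is $p$, which has norm at most $K/\sqrt N$.

### Step 4. Transport

Let $p,p_1,\dots,p_D$ be as in the definition of a linked path. Let $\sigma$ and $\sigma_k$ be the laws of the first vertices of $\eta_p$ and $\eta_{p_k}$. The law of $\eta_p$ is linear in $p$. Hence both $\sigma$ and $\frac1D\sum_k\sigma_k$ are at most $16K\nu$. Also $\|\sigma\|\le2K/\sqrt N$.

Fix a weight $\omega$ on $H$. For each $k$, take an optimal coupling of $\sigma$ and $\sigma_k$ in $H$, and an optimal dual function $f_k$ normalized by $\nu(f_k)=0$. Join the coupled points by a shortest path in $H$. Since $d_\omega(x,y)\le\omega(x)+d_\omega^\circ(x,y)$, the expected length, averaged over $k$, is at most
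$$\langle\sigma,\omega\rangle+\frac1D\sum_k\big(\sigma_k(f_k)-\sigma(f_k)\big)\le\frac{2K\|\omega\|}{\sqrt N}+32K\,\nu\big(\max_k|f_k|\big).$$
By (8), this is at most $194K\log_2(2D)\|\omega\|/\sqrt N$.

Lemma 5 now gives random paths in $H$ from $\sigma$ to $\sigma_k$ whose average load has norm at most $194K\log_2(2D)/\sqrt N$. If the $k$-th path runs from $x$ to $y$, precede it by the reversal of $\eta_p$ conditioned to start at $x$, and follow it by $\eta_{p_k}$ conditioned to start at $y$. The result is an excursion from $p$ to $p_k$. The two end pieces add at most $6K/\sqrt N$ to the norm of the average load. This proves (3). ∎

## 4. Proof of Proposition 7

We choose $\varepsilon$ small first, and then $q_0$ large. Implied constants in this section depend on neither $\varepsilon$ nor $q$. Put
$$N=q^2/\varepsilon^3,\qquad J=\lfloor(\log_2q)/20\rfloor,\qquad I=\lfloor J/2\rfloor,\qquad T=\varepsilon N16^{-J}.$$
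The construction has *rounds* $i=0,\dots,I-1$. All the sizes used below are powers of two, and the divisions are exact when $q$ is large.

### 4.1 The random trees

Cut the linked path $P$ into four equal intervals.

* Cut each of the first two into $q$ equal intervals. These are the *red hubs* and the *blue hubs*. The hubs of each colour are labelled $1,\dots,q$.
* Call the third interval $Y$.
* In the fourth, choose disjoint intervals $Z_i$ with $2^{-i}N/8$ vertices, one for each round. Cut $Z_i$ into $S_i=256^{-i}N/8$ equal intervals, the *switches of round $i$*.

We use (3) to define three kinds of random excursions. Each starts at a uniform vertex of $Y$.

**A link of rank $j$**, for $0\le j<J$. Cut $Y$ into $D_j=2^{9j+10}$ equal parts, and let $p_k$ be uniform on the $k$-th part. Apply (3) with $K=4$, and take $\gamma_k$ for an independent uniform $k$. The load has norm $\lesssim(j+1)/\sqrt N\le2^j/\sqrt N$. The last vertex is uniform on $Y$, and $k$ is independent of the first vertex. So the transition matrix from the first vertex to the last is doubly stochastic, with all entries at most $1/D_j$.

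**A leg of rank $i$**, for $0\le i<I$. Apply (3) with $D=1$, $K=8\cdot2^i$ and $p_1$ uniform on $Z_i$. A leg ends in a uniform switch of round $i$. Its load has norm $\lesssim2^i/\sqrt N$.

**A red or blue stem.** Let $p_k$ be uniform on the $k$-th hub of the given colour. Apply (3) with $D=q$ and $K=4$, and take $\gamma_k$ for an independent uniform $k$, called the *label*. The label is independent of the first vertex. The load has norm $\lesssim J/\sqrt N$.

A red or blue *tree of round $i$* is generated as follows. Take a complete $16$-ary tree whose root has height $J$ and whose leaves have height $i$.

1. Place the root at a uniform vertex of $Y$.
2. If a node of height $j+1$ is placed at $y$, give each child an independent link of rank $j$, conditioned to start at $y$. Place the child at the end of this link.
3. Give each leaf an independent leg of rank $i$, conditioned to start at its position.
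4. Give the root an independent stem of the tree's colour, conditioned to start at its position.

Every node is placed uniformly on $Y$, so each excursion has its unconditioned marginal law. The *label* of the tree is the label of its stem.

Generate $T$ red trees and $T$ blue trees for each round, all independently. Call the collection of all links and legs the *skeleton*. Conditionally on the skeleton, the labels are independent and uniform.

A tree of round $i$ has $t_i=16^{J-i}$ legs. The quantity $\beta=t_i^2/S_i$ does not depend on $i$, and
$$T^2\beta=8q^2/\varepsilon,\qquad T\beta=8\varepsilon16^J\le q^{1/5},\qquad Tt_i/S_i=8\varepsilon16^i.\tag{9}$$

### 4.2 Meetings

A *meeting* is a pair consisting of a red leg and a blue leg that end in the same switch. A given red tree and blue tree of the same round have $\beta$ meetings in expectation. This remains true conditionally on either one of the two trees.

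**Lemma 8.** *A given red tree and blue tree of the same round have a meeting with probability at least $\beta/2$.*

*Proof.* Let the round be $i$. Say that two distinct leaves of a tree *split at rank $j$* if their last common ancestor has height $j+1$. The link matrices are doubly stochastic, and the matrix of rank $j$ has entries at most $1/D_j$. So two such leaves occupy any prescribed pair of positions with probability at most $1/(|Y|D_j)$.

For a fixed switch, the probabilities that a leg started at $y$ ends in it sum to $|Y|/S_i$ over $y\in Y$. Hence the two legs end in any prescribed pair of switches with probability at most
$$\frac{|Y|}{S_i^2D_j}=\frac{2\cdot256^i}{S_iD_j}.\tag{10}$$

Let $\xi$ be the number of meetings of the two trees. Consider an ordered pair of distinct potential meetings. It involves two distinct leaves in at least one of the trees. Let $j$ be the largest rank at which such leaves split. There are at most $t_i^2\,256^{j+1-i}$ ordered pairs with a given $j$. By conditioning on the other tree, we see that both meetings occur with probability at most (10). Therefore
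$$\mathbb E\,\xi(\xi-1)\le\beta\sum_{j\ge0}\frac{2\cdot256^{j+1}}{2^{9j+10}}=\beta.$$
It follows that $\mathbb P(\xi>0)\ge(\mathbb E\xi)^2/\mathbb E\xi^2\ge\beta/2$. ∎

Two excursions *cross* if they share a vertex outside the hubs and switches. The *route* of a leg consists of the leg and the links joining it to the root. Consider a meeting of trees $\tau$ and $\tau'$. A *third tree* is any other tree, of any round.

* The meeting is *obstructed* if a member of one of its two routes crosses a link or leg that belongs to a third tree and has at least the same rank.
* The meeting is *severed* if a member of one of its two routes, or the stem of $\tau$ or $\tau'$, crosses the stem of a third tree.

Whether a meeting is obstructed depends only on the skeleton.

**Lemma 9.** *The expected number of obstructed meetings in round $i$ is $\lesssim2^{-i}q^2$. The expected number of severed meetings in all rounds together is $\lesssim4^{-J}q^2$.*

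*Proof.* Links of rank $j$ occur only in rounds $i\le j$. So there are at most $4(j+1)\varepsilon N16^{-j}$ links and legs of rank $j$.

Fix a leg of $\tau$ and a leg of $\tau'$, of opposite colours, in round $i$. A route has at most two members of each rank. By (1), the probability that the first route has an obstructing crossing is
$$\lesssim\sum_{j\ge i}\sum_{j'\ge j}\frac{2^j2^{j'}}N\,(j'+1)\varepsilon N16^{-j'}\lesssim\varepsilon\sum_{j\ge i}(j+1)4^{-j}\lesssim\varepsilon2^{-i}.$$
This event is determined by the trees other than $\tau'$. Conditionally on those trees, the two legs meet with probability $1/S_i$. The second route is treated in the same way. Summing over all pairs of legs gives the bound $\lesssim\varepsilon2^{-i}T^2\beta\lesssim2^{-i}q^2$.

There are at most $J\varepsilon N16^{-J}$ stems. The load norms of the members of one route and its stem sum to $\lesssim2^J/\sqrt N$. So they cross the stem of a third tree with probability $\lesssim\varepsilon J^28^{-J}$. The same conditioning, summed over all rounds, gives the bound
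$$\lesssim I\,T^2\beta\,\varepsilon J^28^{-J}\lesssim4^{-J}q^2.\qquad∎$$

Let $\Gamma_i$ be the bipartite graph on the trees of round $i$ in which two trees are adjacent if they have an unobstructed meeting. A *quintuple* of round $i$ is a tuple $(w,\tau,\sigma,\tau',\sigma')$ in which $w$ is a switch of round $i$, $\tau\ne\sigma$ are red trees, $\tau'\ne\sigma'$ are blue trees, and all four trees have a leg ending in $w$.

**Lemma 10.** *With probability at least $1/2$, the skeleton has the following properties in every round $i$:*

1. *$\Gamma_i$ has at least $q^2/\varepsilon$ edges.*
2. *At most $q^3$ ordered pairs of distinct edges of $\Gamma_i$ share an end.*
3. *There are at most $\sqrt\varepsilon\,512^iq^2$ quintuples.*

*Proof.* Let $\Xi$ count the red–blue pairs of trees of round $i$ that have a meeting. By Lemma 8 and (9), $\mathbb E\,\Xi\ge4q^2/\varepsilon$. Disjoint pairs are independent, and conditionally on one tree, any other tree meets it with probability at most $\beta$. Hence $\operatorname{Var}\Xi\le(1+2T\beta)\,\mathbb E\,\Xi$. By Chebyshev's inequality, $\Xi\ge2q^2/\varepsilon$ except with probability $\lesssim q^{-9/5}$.

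By Lemma 9, at most $q^2/\varepsilon$ meetings of round $i$ are obstructed, except with probability $\lesssim\varepsilon2^{-i}$. These two events together imply property 1.

The number of pairs in property 2 has expectation at most $2T^3\beta^2=128q^216^J\le128q^{11/5}$. So property 2 fails with probability $\lesssim q^{-4/5}$.

The number of quintuples has expectation at most $S_i(Tt_i/S_i)^4=512\,\varepsilon\,256^iq^2$. So property 3 fails with probability $\lesssim\sqrt\varepsilon\,2^{-i}$.

Summed over the rounds, the failure probability is $\lesssim\sqrt\varepsilon+q^{-4/5}\log q$. This is below $1/2$ for small $\varepsilon$ and large $q$. ∎

### 4.3 Covering almost all pairs of labels

Condition on a skeleton with the properties in Lemma 10. For every edge of every $\Gamma_i$, designate one unobstructed meeting of its two trees.

Reveal the labels round by round. We maintain a set $Q_i$ of missing pairs (red label, blue label), starting from $Q_0=\{1,\dots,q\}^2$.

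In round $i$, call a red–blue pair of trees *wanted* if its pair of labels lies in $Q_i$. For a switch $w$ of this round, let $W_w$ be the graph of wanted pairs among the trees with a leg ending in $w$. Call $w$ *usable* if all edges of $W_w$ have a common end.

A pair $e\in Q_i$ is *served* if some edge of $\Gamma_i$ has label pair $e$ and its designated meeting is at a usable switch. Let $Q_{i+1}$ consist of the pairs in $Q_i$ that are not served.

**Lemma 11.** *Condition also on the labels of the earlier rounds. If $|Q_i|\le512^{-i}q^2$, then $|Q_{i+1}|\le512^{-i-1}q^2$ with probability at least $1/2$.*

*Proof.* For $e\in Q_i$, let $\xi_e$ count the edges of $\Gamma_i$ with label pair $e$. By property 1, its mean $a$ is at least $1/\varepsilon$. By property 2, its variance is at most $a+q^3\cdot q^{-3}\le2a$. Hence $\mathbb P(\xi_e=0)\le2\varepsilon$.

Each unserved $e$ with $\xi_e>0$ gives an edge $\tau\tau'$ of $W_w$ for some unusable switch $w$. Different pairs $e$ give different edges. Since $w$ is unusable, either $W_w$ has an edge disjoint from $\tau\tau'$, or it has edges $\tau\sigma'$ and $\sigma\tau'$ with $\sigma\ne\tau$ and $\sigma'\ne\tau'$. In both cases, $\tau\tau'$ is one of the four red–blue pairs spanned by two disjoint edges of $W_w$.

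An unordered pair of disjoint edges of $W_w$ corresponds to two quintuples. So the number of unserved $e$ with $\xi_e>0$ is at most twice the number of quintuples $(w,\tau,\sigma,\tau',\sigma')$ in which both $\tau\tau'$ and $\sigma\sigma'$ are wanted. A given quintuple has this property with probability $(|Q_i|/q^2)^2$. By property 3,
$$\mathbb E|Q_{i+1}|\le2\varepsilon|Q_i|+2\sqrt\varepsilon\,512^i\,\frac{|Q_i|^2}{q^2}\le4\sqrt\varepsilon\,512^{-i}q^2.$$
For $\sqrt\varepsilon\le2^{-12}$, Markov's inequality completes the proof. ∎

By Lemmas 10 and 11, with probability at least $2^{-I-1}\ge2^{-J/2-1}$ the skeleton has the three properties and
$$|Q_I|\le512^{-I}q^2\le2^{-J}q^2.$$
By Lemma 9, the probability that more than $2^{-J}q^2$ meetings are severed is $\lesssim2^{-J}$. For large $q$, this is smaller than $2^{-J/2-1}$.

We can therefore fix an outcome in which $|Q_I|\le2^{-J}q^2$ and at most $2^{-J}q^2$ meetings are severed. A meeting serves at most one pair of labels. Hence all but at most
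$$2^{1-J}q^2\le4q^{2-1/20}\tag{11}$$
pairs of labels are served by a meeting that is neither obstructed nor severed.

### 4.4 The branch sets

We assign disjoint vertex sets, called *territories*, to the trees. Initially all territories are empty. Process the excursions one at a time in the following order: first all stems; then, for $j=J-1,\dots,0$, all links of rank $j$ followed by all legs of rank $j$.

Stems are traversed backwards, from hub to root. Links and legs are traversed away from the root. A link or leg is skipped unless the preceding excursion on the way from the hub was completed.

While traversing an excursion of $\tau$, add its vertices outside the hubs and switches to the territory of $\tau$. If the next vertex already belongs to the territory of another tree, stop. In that case the excursion is *blocked* by that tree. Otherwise it is *completed*.

For each hub, form a *branch set* from the hub and the territories of all trees with its colour and label. These $2q$ sets are disjoint and connected.

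For each usable switch $w$ such that $W_w$ has an edge, choose a common end of the edges of $W_w$ and call it the *centre* of $w$. If $w$ is adjacent to the territory of its centre, add $w$ to the branch set of the centre. The branch sets remain disjoint and connected.

Suppose a pair of labels is served by a meeting of $\tau$ and $\tau'$ at $w$ that is neither obstructed nor severed. We check that the two corresponding branch sets are adjacent.

*Case 1: some excursion in the two routes or the two stems is blocked.* By symmetry, say it belongs to $\tau$. The blocking vertex was claimed by an excursion processed earlier. That excursion is a stem, or else both excursions are links or legs and the earlier one has at least the same rank. Since the meeting is neither severed nor obstructed, the blocking tree is $\tau'$. The vertex just before the blocking vertex lies in the hub or the territory of $\tau$. So the two branch sets are adjacent.

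*Case 2: none is blocked.* Then both stems and both routes are completed, so both territories are adjacent to $w$. Since $\tau\tau'$ is an edge of $W_w$, the centre of $w$ is $\tau$ or $\tau'$. Thus $w$ was added to one of the two branch sets, and it is adjacent to the other.

By (11), we obtain as a minor a bipartite graph with $q$ vertices on each side, in which at most a fraction $4q^{-1/20}$ of the red–blue pairs are nonadjacent.

### 4.5 The complete minor

In this bipartite graph, choose $\lfloor q/80\rfloor$ disjoint groups uniformly at random, each with $40$ red and $40$ blue vertices. A group fails to induce a complete bipartite graph with probability $\lesssim q^{-1/20}$.

If two groups are nonadjacent, then $40$ specified disjoint red–blue pairs are all nonadjacent. Revealing these pairs one at a time shows that, for large $q$, this has probability at most $(8q^{-1/20})^{40}\lesssim q^{-2}$.

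So the expected number of disconnected groups plus nonadjacent pairs of groups is $\lesssim q^{19/20}$. Fix an outcome attaining this bound. Discard each disconnected group and one group from each nonadjacent pair. For large $q$, at least $q/100$ groups remain. They are connected and pairwise adjacent. This proves Proposition 7, and with it Theorem 2. ∎

## 5. Proof of Theorem 1

Theorem 2 holds for every measure, so it can be applied recursively. The next lemma does this while losing only a constant factor.

**Lemma 12.** *Let $G$ have no $K_h$ minor, let $k\ge2$, and let $\mu$ be a probability measure with $\mu(v)\le\delta/(4k)$ for every vertex $v$. There are a weight $\omega$ with $\|\omega\|^2\lesssim h^2k$ and at least $k/2$ disjoint sets $A_i$ such that*
$$\mu(A_i)\ge\delta/(4k)\qquad\text{and}\qquad d_\omega(A_i,A_j)\ge1\quad(i\ne j).$$

*Proof.* We first show how to split a set $U$ of measure $s>1/k$, given an integer $r\ge1$. Apply Theorem 2 to the whole graph $G$, with $\mu$ conditioned on $U$. This gives sets $A,B\subseteq U$ of measure at least $\delta s$ and a weight $\rho$. Every vertex has measure at most $\delta s/4$, so we can shrink $A$ until $\delta s/4\le\mu(A)\le\delta s/2$. Then replace $B$ by $B\setminus A$.

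The $\rho$-Lipschitz function $f=\min(1,d^\circ_\rho(A,\cdot))$ equals $0$ on $A$ and $1$ on $B$. For some $0\le j<r$, the set $U\cap\{j/r<f<(j+1)/r\}$ has measure at most $s/r$. Discard this set, and keep
$$U'=U\cap\{f\le j/r\},\qquad U''=U\cap\{f\ge(j+1)/r\}.$$
Both have measure between $\delta s/4$ and $\theta s$, where $\theta=1-\delta/4$. They are at distance at least $1$ for the weight $r\rho$, whose squared norm is $\lesssim r^2h^2$.

Starting from $V$, split every set of measure $s>1/k$ in this way, using $r=\lceil\Lambda(ks)^{1/4}\rceil$ for a large absolute constant $\Lambda$. The split sets containing a given vertex form a chain. Their values of $ks$, from the smallest upward, are at least $1,\theta^{-1},\theta^{-2},\dots$. Integrating over the vertex gives, for every $a>0$,
$$\sum_{U\text{ split}}\mu(U)\,(k\mu(U))^{-a}\le\frac1{1-\theta^a}.$$

With $a=1/4$, this shows that the total discarded measure is at most $1/2$ if $\Lambda$ is large enough. With $a=1/2$, it shows that
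$$\sum_{U\text{ split}}r^2\lesssim\sum_{U\text{ split}}(k\mu(U))^{1/2}\lesssim k.$$

Let $\omega$ be the pointwise maximum of all the weights $r\rho$, and let the $A_i$ be the final sets. Each has measure between $\delta/(4k)$ and $1/k$, and together they have measure at least $1/2$. Any two of them were separated by one of the splits. ∎

*Proof of Theorem 1.* Order the vertices so that $m(v_1)\ge m(v_2)\ge\cdots$. Then $m^{(k)}=\sum_{j\ge k}m(v_j)$.

Suppose first that $m(v_k)>\delta m^{(k)}/(16k)$. Use the functions supported on $\{v_1,\dots,v_k\}$. Since $\mathcal E(f)\le2\Delta_c\sum_vf(v)^2$, we get
$$\lambda_k\le2\Delta_c/m(v_k)\lesssim k\Delta_c/m^{(k)}.$$

Otherwise, let $\mu$ be the restriction of $m/m^{(k)}$ to $\{v_j:j\ge k\}$. Apply Lemma 12 with $4k$ in place of $k$. We obtain a weight $\omega$ and at least $2k$ sets $A_i$. Put
$$f_i=\max\big(0,\,1-2d_\omega^\circ(A_i,\cdot)\big).$$
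These functions have disjoint supports, and $\sum_vm(v)f_i(v)^2\ge\delta m^{(k)}/(16k)$.

For an edge $uv$, at most two of the $f_i$ are nonzero at $u$ or $v$. Each changes by at most $2(\omega(u)+\omega(v))$ along the edge. Hence
$$\sum_i\mathcal E(f_i)\le16\Delta_c\|\omega\|^2\lesssim\Delta_ch^2k,\qquad\mathcal E\Big(\sum_ia_if_i\Big)\le2\sum_ia_i^2\,\mathcal E(f_i).$$
So $k$ of the functions have $\mathcal E(f_i)\lesssim\Delta_ch^2$. On their span, the Rayleigh quotient is $\lesssim\Delta_ch^2k/m^{(k)}$. ∎

## 6. Separators, metric graphs and sharpness

*Proof of Corollary 3.* Take $A,B,\omega$ from Theorem 2. For $0<t<1$, put
$$S_t=\{v:\ d_\omega(A,v)-\omega(v)<t\le d_\omega(A,v)\}.$$
On any $A$–$B$ path, the first vertex $v$ with $d_\omega(A,v)\ge t$ belongs to $S_t$. So every component of $G-S_t$ misses $A$ or $B$, and has measure at most $1-\delta$.

For uniformly random $t$, the expected cost of $S_t$ is at most $\langle\kappa,\omega\rangle\lesssim h\|\kappa\|$. Delete a set $S_t$ of at most this cost. If a component of measure greater than $1/2$ remains, repeat inside it with the conditioned measure. Since $(1-\delta)^{70}<1/2$, at most $70$ steps are needed. ∎

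*Proof of Theorem 4.* The numbers $\lambda_k(\mathcal G)$ are the min–max values of $\int|F'|^2/\int F^2$ over continuous functions $F$ that are $H^1$ on each edge. Call an edge *long* if $l_e>L/(4k)$, and *short* otherwise.

If the long edges have total length at least $L/2$, they contain $k$ disjoint open intervals of length $L/(4k)$. The first Dirichlet eigenfunctions of these intervals give $\lambda_k(\mathcal G)\le(4\pi k/L)^2$.

Otherwise, cut every edge into three equal parts. The resulting graph is simple, and it has no $K_h$ minor because $h\ge4$. Give each part the reciprocal of its length as conductance, so that $\Delta_c\le6d_*$. On each short edge $e$, give one of the two new vertices mass $l_e$. All other masses are zero. Then $m^{(k)}\ge L/2-L/4=L/4$.

If $F$ is the piecewise linear extension of a function $f$ on the vertices, then
$$\int|F'|^2=\mathcal E(f),\qquad\int F^2\ge\frac1{18}\sum_vm(v)f(v)^2.$$
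Theorem 1 now gives $\lambda_k(\mathcal G)\lesssim h^2k\,d_*/L$. ∎

The term $k^2/L^2$ in Theorem 4 is necessary, by Weyl's law for a fixed metric graph.

**Sharpness of Theorem 1.** For bounded degree, optimality is shown in [KS, Proposition A.2]. The following variant includes the dependence on $\Delta$.

Let $h\ge5$, $k\ge2$ and $s\ge1$. Take a cubic expander $G_0$ with $\Theta(h^2)$ vertices and fewer than $\binom h2$ edges. It has no $K_h$ minor. Replace each edge by $s$ internally disjoint paths of length two. The resulting graph $G_1$ has no $K_h$ minor, has maximum degree $\Delta=3s$, and has $\Theta(\Delta h^2)$ vertices.

Let $f$ be a function on $G_1$, and let $a$ be its mean on $V(G_0)$. Every new vertex is adjacent to an old one, and every old vertex has degree $3s$. Using this and the spectral gap of $G_0$,
$$\sum_{v\in V(G_1)}(f(v)-a)^2\lesssim\mathcal E_{G_1}(f)+s\sum_{v\in V(G_0)}(f(v)-a)^2\lesssim\mathcal E_{G_1}(f)+s\,\mathcal E_{G_0}(f)\le3\,\mathcal E_{G_1}(f).$$
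Hence $\lambda_2(G_1)\gtrsim1$. The disjoint union of $k-1$ copies of $G_1$ has $n=\Theta(\Delta h^2k)$ vertices, and its $k$-th eigenvalue is $\lambda_2(G_1)$. It therefore satisfies $\lambda_k\gtrsim\Delta h^2k/n$, which matches Theorem 1.
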